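\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Infinitely many minimal surfaces of each type in $S^3$]
{Infinitely many minimal surfaces of each topological type in the three dimensional sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We span long geodesic polygons by least area disks in the universal cover of a solid torus bounded by two Clifford tori, and extend the disks by reflection. This gives every closed surface of negative Euler characteristic, orientable or not, infinitely many minimal immersions into the round three dimensional sphere. They have no branch points, they are not multiple covers, and their areas tend to infinity. For odd genus $g\geq 3$, at least $cA^{(g+1)/2}$ of them have area at most $A$. For every $g\geq 2$, infinitely many of them carry the order $4(g+1)$ group action of Lawson's surface $\xi_{g,1}$.
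\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

In \cite{L} Lawson proved that every closed surface except the projective plane can be minimally immersed in the round sphere $S^3$. He solved the Plateau problem for a geodesic polygon and continued the solution by $\pi$-rotations around the edges. When the Euler characteristic is not negative, one also knows whether the number of such immersions is finite. A minimal two sphere is totally geodesic by Almgren \cite{A}. The torus and the Klein bottle have infinitely many minimal immersions, namely Lawson's surfaces $\tau_{m,k}$, and Hitchin \cite{H} later described all minimal tori. In contrast, Lawson's families $\xi_{m,k}$ and $\eta_{m,k}$ contain only finitely many surfaces of each negative Euler characteristic.

Many more surfaces of higher genus have been found since. Reflection methods were used by Karcher, Pinkall and Sterling \cite{KPS}, by Choe and Soret \cite{CSo}, and by Bai, Wang and Wang \cite{BWW}, who obtained their quadrilaterals from the Hopf fibration. Other examples come from gluing \cite{KY}, from equivariant min-max theory \cite{K} and from eigenvalue optimization \cite{KKMS}. All these surfaces are embedded, so their areas are bounded in terms of the genus by Choi and Wang \cite{CW}. Each construction gives new surfaces by letting the genus grow. Infinite families of one fixed higher genus are known in spheres of higher dimension, see \cite{HK} and \cite{C}. As far as we know, the following question in $S^3$ has been open for every topological type.

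{\bf Question :} Does a closed surface of negative Euler characteristic have infinitely many non-congruent minimal immersions into $S^3$? Can their areas be arbitrarily large?

In this paper both parts are answered affirmatively for all topological types. Surfaces are connected, and immersions have no branch points. We call an immersion \emph{primitive} if it does not factor through a covering of degree greater than one. Our results are as follows.

\begin{itemize}
\item Every closed surface of negative Euler characteristic has a sequence of primitive minimal immersions into $S^3$ whose areas tend to infinity and whose conformal structures are pairwise different (Theorem \ref{Thm:main}). Hence the sphere and the projective plane are the only closed surfaces with finitely many primitive minimal immersions.
\item The number of these immersions with area at most $A$ grows at least like $A^k$, where $k$ is any of the values allowed by Table \ref{tab:types} (Theorem \ref{Thm:count}). For odd genus $g\geq3$ one can take $k=(g+1)/2$.
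\item For every $g\geq 2$, the group action of order $4(g+1)$ on $\xi_{g,1}$ is realized by isometries on infinitely many of them (Proposition \ref{Pro:sym}).
\end{itemize}

The action in the last item is, for most $g$, the maximal extendable action of \cite{WWZZ} which is considered in \cite{BWW}. Among embedded minimal surfaces, $\xi_{g,1}$ is determined by its genus and symmetries \cite{KW, KLW}. So this uniqueness, like the area bound of \cite{CW} and the compactness theorem of \cite{CSc}, fails for immersions in every genus $g\geq2$. Our surfaces of large area are not embedded. We do not settle whether a given genus can have infinitely many embedded minimal surfaces.

\begin{table}[h]
\caption{The two families ($n\geq2$, $k\geq1$, $\mathbf j=(j_1,\dots,j_k)$)}\label{tab:types}
\centerline{
\begin{tabular}{|c|c|c|c|}
\hline surface & angles $\pi/n$ & angles $\pi/2$ & topological type\\ \hline
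$S_O(n;\mathbf j)$ & $2$ & $2k$ & orientable of genus $nk-1$\\
$S_N(n;\mathbf j)$ & $1$ & $2k+1$ & $n(2k-1)$ cross-caps\\ \hline
\end{tabular}}
\end{table}

The construction starts from the following observation. If two opposite edges of Lawson's quadrilateral are prolonged by whole turns around their great circles, then the angles and the $\pi$-rotations do not change. So neither does the abstract surface obtained by reflection. What has to be found is a minimal disk which spans the long polygon and has no branch points, in particular none at the corners. In \cite{L} and \cite{BWW} the disk is controlled by the convex hull of the polygon, but the convex hull of a long polygon is all of $S^3$. We replace it by the universal cover of a solid torus which lies between two Clifford tori. All four great circles of the quadrilateral run along the boundary of this domain. There the two long sides can also turn together from one pair of circles to the other, and the lengths $j_1\pi,\dots,j_k\pi$ of the straight stretches are free parameters.

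Clifford tori have been used as barriers before. Gro{\ss}e-Brauckmann \cite{GB} solved Plateau problems for long polygons in covers of solid Clifford tori, in order to get non-compact surfaces of constant mean curvature in $\R^3$ by conjugation. Mean convex domains bounded by ruled minimal surfaces also appear in \cite{CSo} and in the work of Bernstein and Ketover \cite{BK}. What is new here is a family of long polygons which all give closed unbranched surfaces of one topological type, and the resulting theorems.

In section \ref{Sec:basic} we describe four great circles, their group, and the solid torus. In section \ref{Sec:construction} we define the polygons and determine the closed surfaces which they generate. In section \ref{Sec:existence} we recall the existence theorem of Meeks and Yau, prove a form of the maximum principle, and use it to exclude branch points. In section \ref{Sec:number} we distinguish and count the surfaces, and discuss their symmetry.

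\section{On spherical geometry and Clifford tori}\label{Sec:basic}

\subsection{Four great circles and their $\pi$-rotations}

Let $S^3$ be the unit sphere in $\C^2$, with coordinates $(z,w)$. Fix an integer $n\geq2$ and let $a=\pi/n$. The letters $\e,\delta$ denote signs, which we identify with $\pm1$. Let
$$P_\e=(e^{i\e a/2},0),\qquad Q_\delta=(0,e^{i\delta\pi/4}),\qquad c_{\e\delta}(s)=\cos s\,P_\e+\sin s\,Q_\delta .$$
The four great circles $c_{\e\delta}$ contain the edges of the quadrilateral $P_+Q_+P_-Q_-$, from which Lawson built $\xi_{n-1,1}$. The circles $c_{\e+}$ and $c_{\e-}$ meet orthogonally at $\pm P_\e$. The circles $c_{+\delta}$ and $c_{-\delta}$ meet at $\pm Q_\delta$, where their directions $P_+$ and $P_-$ make the angle $a$. The $\pi$-rotations around $c_{\e\delta}$ and around the circle $\{w=0\}$ are
$$\rho_{\e\delta}(z,w)=(e^{i\e a}\bar z,\ \delta i\bar w),\qquad \tau(z,w)=(z,-w).$$

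\begin{lemma}\label{Lem:group}
(a) We have $\rho_{+\delta}\rho_{-\delta}(z,w)=(e^{2ia}z,w)$ and $\rho_{\e+}\rho_{\e-}=\tau$.

(b) The group $G$ generated by $\rho_{++},\rho_{+-},\rho_{--}$ consists of the $4n$ maps
$$(z,w)\mapsto(e^{2ima}z,\pm w),\qquad (z,w)\mapsto(e^{i(2m+1)a}\bar z,\pm i\bar w),\qquad 0\leq m<n .$$
It contains $\rho_{-+}$ and $\tau$. It preserves the set $\{Q_-,-Q_-\}$ and the plane $\Pi=\C\times\{0\}$.

(c) The distance between the circles $c_{\e\delta}$ and $c_{-\e,-\delta}$ is at least $a$.
\end{lemma}

\begin{proof}
Part (a) is a direct computation. The maps listed in (b) form a group containing all $\rho_{\e\delta}$. By (a), each of them is a product of the three generators. The last assertion of (b) can be read from the list. For (c), note that $\langle c_{\e\delta}(s),c_{-\e,-\delta}(t)\rangle=\cos a\cos s\cos t\leq\cos a$.
\end{proof}

\subsection{Two Clifford tori}

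Consider the quadratic forms
$$F_\e(z,w)=\re\big((\sin a+i\e\cos a)z^2+w^2\big).$$
After a rotation of the $z$-plane $F_\e$ becomes $\re(z^2+w^2)$. Hence $T_\e=\{F_\e=0\}\cap S^3$ is a Clifford torus, and in particular a minimal surface. The two tori coincide when $n=2$. Let
$$U=\{x\in S^3\mid F_+(x)\geq0,\ F_-(x)\geq0\}.$$

\begin{lemma}\label{Lem:tori}
(a) The circle $c_{\e\delta}$ lies in $T_\e\cap U$, and $F_\e(P_{-\e})=\sin 2a$.

(b) The arc $\{(e^{i\alpha},0)\mid |\alpha|\leq a/2\}$ from $P_-$ to $P_+$ and its antipodal arc lie in $U$. Their midpoints do not lie on $T_+\cup T_-$.

(c) At the points $\pm Q_\delta$ both tori have the tangent plane $\Pi$.
\end{lemma}

\begin{proof}
We have $F_\e(re^{i\alpha},w)=r^2\sin(a-2\e\alpha)+\re w^2$. So $F_\e(c_{\e\delta}(s))=0$ and $F_{-\e}(c_{\e\delta}(s))=\sin2a\cos^2s\geq0$. This gives (a), and the same formula gives (b). At a point with $z=0$ the differential of $F_\e$ is $2\re(w\,dw)$, which gives (c).
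\end{proof}

\subsection{The universal cover of $U$}

Write $p=(\re z,\re w)$ and $q=(\im z,\im w)$. Then $U$ is given by
$$\sin a\,q_1^2+q_2^2+2\cos a\,|p_1q_1|\leq\sin a\,p_1^2+p_2^2 ,$$
so it misses the great circle $\{p=0\}$. The universal cover of the complement of this circle is $W=\R\times\R^2$, with coordinates $(\theta,y)$ and covering map
$$\mathcal P:W\rightarrow S^3,\qquad p=\frac{(\cos\theta,\sin\theta)}{\sqrt{1+|y|^2}},\qquad q=\frac{y}{\sqrt{1+|y|^2}} .$$
We give $W$ the pulled back metric. Each level set of $\theta$ is an open great hemisphere, in which the straight segments of the $y$-plane are geodesics. Moreover $|\nabla\theta|^2=1/|p|^2=1+|y|^2$. The preimage $\wt U$ of $U$ is
\begin{equation}\label{eq:U}
\sin a\,y_1^2+y_2^2+2\cos a\,|y_1\cos\theta|\leq\sin a\cos^2\theta+\sin^2\theta .
\end{equation}
For $t_0<t_1$ let $B[t_0,t_1]=\wt U\cap\{t_0\leq\theta\leq t_1\}$.

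\begin{lemma}\label{Lem:cover}
(a) Every level set of $\theta$ in $\wt U$ is a compact convex disk. The set $B[t_0,t_1]$ is a three dimensional ball, and $|\nabla\theta|^2\leq1+1/\sin a$ on it.

(b) There is an increasing diffeomorphism $\vartheta$ of $\R$, with $\vartheta(s)=s$ for $s\in\frac\pi2\mathbb Z$, such that each $c_{\e\delta}$ has a lift $\tilde c_{\e\delta}:\R\to\partial\wt U$ with $\theta(\tilde c_{\e\delta}(s))=\vartheta(s)$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:U} is a convex function of $y$. It vanishes at $y=0$ and is at least $\sin a\,|y|^2$. The right side lies between $\sin a$ and $1$. So the level sets are compact convex sets which contain $0$ in their interior and vary continuously with $\theta$, and $|y|^2\leq1/\sin a$ on them. This proves (a). Along $c_{\e\delta}$ we have $p=(\cos\frac a2\cos s,\frac1{\sqrt2}\sin s)$, independently of $\e$ and $\delta$. Let $\vartheta(s)$ be the continuous argument of this vector with $\vartheta(0)=0$. This proves (b).
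\end{proof}

Note that $\tilde c_{\e\delta}(s)$ does not depend on $\delta$ when $\sin s=0$, and does not depend on $\e$ when $\cos s=0$. There are no other coincidences among the four lifts.

\section{The construction of the surfaces}\label{Sec:construction}

\subsection{The long polygons}\label{ssec:polygon}

Let $k\geq1$, and let $\mathbf j=(j_1,\dots,j_k)$ be a tuple of positive integers. Put $J_0=0$, $J_i=j_1+\dots+j_i$ and $J=J_k$. We define two paths $\lambda_+$ and $\lambda_-$ in $\partial\wt U$ by
$$\lambda_\e(s)=\begin{cases}
\tilde c_{\e,-}(s), & -\pi/2\leq s\leq0,\\
\tilde c_{\e,(-1)^{i-1}\e}(s), & J_{i-1}\pi\leq s\leq J_i\pi,\quad 1\leq i\leq k,\\
\tilde c_{\e,+}(s), & J\pi\leq s\leq J\pi+\pi/2 .
\end{cases}$$
They are continuous, since $\delta$ changes only at multiples of $\pi$. They have the same initial point $V$, which lies over $-Q_-$, and the same end point $V'$, which lies over $(-1)^JQ_+$. For $0\leq s\leq J\pi$ they run along two opposite circles $c_{+\delta}$ and $c_{-,-\delta}$. We close them up in two ways.

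$\Gamma_O(n;\mathbf j)$: This is the union of $\lambda_+$ and $\lambda_-$. Its domain is $B=B[-\pi,J\pi+\pi]$. If $n=2$, we always assume that $k\geq2$ and $j_1,j_2\geq2$.

$\Gamma_N(n;\mathbf j)$: We stop both paths at $s=J\pi$, and join their end points by the geodesic segment in the level $\theta=J\pi$. This segment lies over one of the arcs in Lemma \ref{Lem:tori}(b), and we call it the \emph{chord}. The domain is $B=B[-\pi,J\pi]$.

Below $\Gamma$ denotes either polygon and $B$ its domain. An \emph{edge} of $\Gamma$ is a maximal geodesic arc in it, and the angle at a vertex is the angle in $(0,\pi)$ between the two edges leaving it. The letters $c$ and $C$ without subscripts denote positive constants which depend only on $n$ and $k$.

\begin{lemma}\label{Lem:polygon}
(a) $\Gamma$ is a Jordan curve in $\partial B$ with $2k+2$ edges. The angle at $V$, and at $V'$ in the case of $\Gamma_O$, is $\pi/n$. All other vertices lie over the points $\pm P_\e$ and have angle $\pi/2$.

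(b) The $\pi$-rotations around the images in $S^3$ of the edges of $\Gamma$ generate $G$.

(c) $\Gamma$ bounds a Lipschitz disk in $B$ of area at most $CJ$.
\end{lemma}

\begin{proof}
(a) The function $\theta$ increases along each path, and $\theta(\lambda_+(s))=\theta(\lambda_-(s))$. For $-\pi/2<s<J\pi+\pi/2$ the points $\lambda_+(s)$ and $\lambda_-(s)$ are different: either $\cos s\neq0$, or $0<s<J\pi$ and the two paths have different $\delta$. So $\Gamma$ is a Jordan curve. The paths lie in $\partial\wt U$, and the chord lies in the top face of $B$.

The edges at $V$ have the directions $P_+$ and $P_-$, and those at $V'$ have the directions $(-1)^JP_\pm$. A path has a further vertex exactly where its sign $\delta$ changes, and there the angle is $\pi/2$. This happens to $\lambda_+$ alone at $s=0$, and to both paths at $s=J_i\pi$ for $1\leq i<k$. In $\Gamma_O$ it also happens to exactly one path at $s=J\pi$. In $\Gamma_N$ the chord is orthogonal to both paths. So the numbers of vertices are as in Table \ref{tab:types}.

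(b) The three edges starting at $V$ and at $\lambda_+(0)$ give $\rho_{+-}$, $\rho_{--}$ and $\rho_{++}$. The other edges give some $\rho_{\e\delta}$ or $\tau$. Now apply Lemma \ref{Lem:group}.

(c) For each $s$ join $\lambda_+(s)$ to $\lambda_-(s)$ by the segment in their common level. By Lemma \ref{Lem:cover}(a) these segments form a disk in $B$ bounded by $\Gamma$. The levels $\theta\in\frac\pi2\mathbb Z$ cut it into at most $2J+2$ pieces. Up to the deck transformation $\theta\mapsto\theta+2\pi$, there are only finitely many possible pieces.
\end{proof}

\subsection{The closed surfaces}\label{ssec:closed}

Let $\triangle$ be the closed unit disk, and choose a homeomorphism from $\partial\triangle$ to $\Gamma$. It makes $\triangle$ a polygon. For an edge $E$ let $\rho_E\in G$ be the corresponding $\pi$-rotation. Define
$$S=(G\times\triangle)/\sim\ ,$$
where the equivalence relation is generated by $(\gamma,x)\sim(\gamma\rho_E,x)$ for $x\in E$. We write $S_O(n;\mathbf j)$ or $S_N(n;\mathbf j)$ when we need to name the polygon.

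At a vertex of angle $\pi/l$ the two $\pi$-rotations generate a dihedral group of order $2l$, so exactly $2l$ copies of $\triangle$ meet there. Hence $S$ is a closed surface, and it is connected by Lemma \ref{Lem:polygon}(b). It has a conformal structure which extends that of the copies of $\triangle$. Indeed, map a neighborhood in $\triangle$ of a point of an open edge conformally to a half disk, map a neighborhood of a vertex of angle $\pi/l$ to a sector of angle $\pi/l$, and extend these charts by reflection. The group $G$ acts on $S$ from the left by conformal maps, which may reverse orientation. It permutes the copies of $\triangle$ simply transitively.

\begin{lemma}\label{Lem:type}
$S_O(n;\mathbf j)$ is orientable of genus $nk-1$. $S_N(n;\mathbf j)$ is the connected sum of $n(2k-1)$ projective planes.
\end{lemma}

\begin{proof}
There are $4n$ faces and $4n(k+1)$ edges. A vertex of $\Gamma$ of angle $\pi/l$ gives $2n/l$ vertices of $S$. Therefore
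\begin{align*}
\chi(S_O)&=4n-4n(k+1)+4+2kn=4-2nk,\\
\chi(S_N)&=4n-4n(k+1)+2+(2k+1)n=2-n(2k-1).
\end{align*}
Each $\rho_E$ acts on $S$ as a reflection. So $S$ is orientable if and only if some homomorphism $G\to\{\pm1\}$ sends every $\rho_E$ to $-1$. For $\Gamma_O$, send the complex linear elements of $G$ to $1$ and the antilinear ones to $-1$. For $\Gamma_N$ there is no such homomorphism, because $\rho_{++}$, $\rho_{+-}$ and their product $\tau$ all belong to edges.
\end{proof}

\section{The existence of the minimal immersions}\label{Sec:existence}

\subsection{The existence theorem of Meeks and Yau}

Let $B$ be a compact domain with piecewise smooth boundary in a Riemannian three manifold. Suppose that every face of $B$ lies in a smooth surface which has $B$ on one side, and whose mean curvature vector is zero or points to that side. This is condition (C) of \cite{MY2}. The following statement is contained in \cite[Theorems 1 and 2]{MY2}; see also \cite{MY1}.

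\begin{theorem}\label{Thm:MY}
Let $B$ be as above, and let $\Gamma\subset\partial B$ be a piecewise smooth Jordan curve which is null homotopic in $B$. Then there is a continuous map $u:\triangle\to B$ which maps $\partial\triangle$ homeomorphically onto $\Gamma$ and has least area among the disks in $B$ bounded by $\Gamma$. It is an embedding, and in the interior of $\triangle$ it is a conformal minimal immersion. Two such disks either have the same image or meet only along $\Gamma$.
\end{theorem}

Our ball $B\subset W$ is the intersection of the closed domains $\{F_\pm\circ\mathcal P\geq0\}$, $\{\theta\geq t_0\}$ and $\{\theta\leq t_1\}$, all of which have smooth minimal boundaries. By \eqref{eq:U}, the sets $y_1=0$ and $\cos\theta=0$ cut $\partial B\cap\partial\wt U$ into finitely many smooth faces. When $n\geq3$ the two tori are tangent over $\pm Q_\delta$. There $\partial B$ consists of four smooth right angled sectors, lying alternately in $T_+$ and $T_-$; condition (C) does not require the faces to be transverse. So Theorem \ref{Thm:MY} applies to the polygons of section \ref{ssec:polygon}.

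Fix such a disk $u$, and use $u|_{\partial\triangle}$ in the definition of $S$. Then
$$f:S\rightarrow S^3,\qquad f([\gamma,x])=\gamma(\mathcal P(u(x)))$$
is well defined, continuous and $G$-equivariant. The map $u$ is smooth up to the open edges by \cite{HH}. By Lawson's reflection principle \cite[Section 3]{L}, $f$ is weakly conformal and harmonic away from the vertices of $S$. It has finite energy, so it is also smooth at the vertices \cite[Theorem 3.6]{SU}. Thus $f$ is a real analytic, weakly conformal harmonic map. It remains to show that it has no branch points on the edges or at the vertices.

\subsection{The maximum principle and a basic lemma}

We use the maximum principle in the following form, which is of Hartman--Wintner type.

\begin{lemma}\label{Lem:max}
Let $f$ be a nonconstant, real analytic, weakly conformal harmonic map from a neighborhood of $0\in\C$ to $S^3$. Let $T$ be a Clifford torus or a great sphere through $f(0)$, let $d$ be the signed distance to $T$, and let $h=d\circ f$. Then
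$$f(\zeta)=f(0)+\re(X\zeta^\mu)+O(|\zeta|^{\mu+1}),$$
where $\mu\geq1$, and $X\in\C^4$ has orthogonal real and imaginary parts of equal nonzero length. If $h$ is not identically zero, then
$$h(\zeta)=\re(b\zeta^m)+O(|\zeta|^{m+1})\qquad\text{with } b\neq0,\ m\geq\mu .$$
\end{lemma}

\begin{proof}
Let $\mu$ be the vanishing order of $f-f(0)$. Since $\Delta f=-|\nabla f|^2f=O(|\zeta|^{2\mu-2})$, the lowest term of $f-f(0)$ is harmonic. It is conformal because $f$ is. This gives the first expansion.

Away from the branch points, let $\nu$ be the unit normal of $f$ and $\kappa^2$ the conformal factor. Since $f$ is harmonic,
$$\Delta h=\kappa^2\big(\Delta_{S^3}d-\nabla^2d(\nu,\nu)\big).$$
As $T$ is minimal, $\Delta_{S^3}d=O(|d|)$. As $\nabla^2d(\nabla d,\cdot)=0$, the term $\nabla^2d(\nu,\nu)$ is bounded by a constant times $1-\langle\nu,\nabla d\rangle^2=|\nabla h|^2/\kappa^2$. Hence $\Delta h=O(|h|+|\nabla h|^2)$ near $0$. If $h$ vanishes to order $m$, then $\Delta h=O(|\zeta|^{m-1})$, and so the lowest term of $h$ is harmonic. Finally $m\geq\mu$, because $|h|$ is at most the distance from $f(\zeta)$ to $f(0)$.
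\end{proof}

Call $T_+$ and $T_-$ the \emph{barriers}. In the case of $\Gamma_N$ we also count as a barrier the great sphere $\{\re w=0\}$, which contains the image of the level $\theta=J\pi$.

\begin{lemma}\label{Lem:notin}
The image $\mathcal P(u(\triangle))$ is not contained in a barrier.
\end{lemma}

\begin{proof}
The curve $\mathcal P(\Gamma)$ contains $-Q_-$, which is not on the great sphere. It contains $P_+$ and $P_-$, so for $n\geq3$ it lies on neither torus, by Lemma \ref{Lem:tori}(a). For $n=2$ and $\Gamma=\Gamma_N$, the midpoint of the chord is not on the torus, by Lemma \ref{Lem:tori}(b).

There remains the case $n=2$ and $\Gamma=\Gamma_O$. Now $\partial\wt U$ is the cylinder $y=(\cos\varphi,\sin\varphi)$, with the flat metric $\frac12(d\theta^2+d\varphi^2)$. Suppose that $u(\triangle)$ lies in it. Then $\Gamma$ bounds a disk $D_0$ in the cylinder, and $u$ covers $D_0$. So $D_0$ has least area in $B$.

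For $J_{i-1}\pi\leq s\leq J_i\pi$ we have $\lambda_\e(s)=\big(s,\e(\cos s,(-1)^{i-1}\sin s)\big)$. Thus over $0\leq\theta\leq J\pi$ the two paths cut the cylinder into two zigzag bands of width $\pi/2$, and $D_0$ contains one of them. The band turns by a right angle at $\theta=j_1\pi$. Rescale lengths so that its width is $1$. The two stretches next to this turn then have lengths $2j_1\geq4$ and $2j_2\geq4$. So in suitable Cartesian coordinates $(x_1,x_2)$ the band contains
$$L=([0,4]\times[0,1])\cup([0,1]\times[0,4]).$$
The second variation of area of the Clifford torus is $\int|\nabla\psi|^2-4\psi^2$, which in the new units reads $I(\psi)=\int|\nabla\psi|^2-\pi^2\psi^2$. Let
$$\psi=x_1\sin\pi x_2+x_2\sin\pi x_1\ \text{ on }[0,1]^2,\qquad \psi=\tfrac13(4-x_1)\sin\pi x_2\ \text{ on }[1,4]\times[0,1],$$
and define $\psi$ symmetrically on the other arm of $L$. Then $\psi$ is Lipschitz and nonnegative, and vanishes on $\partial L$. The square contributes $\frac12+\frac12-2$ to $I(\psi)$, and each arm contributes $\frac16$. So $I(\psi)=-\frac23$. Pushing $D_0$ into $B$ with normal speed $\psi$ therefore decreases its area, a contradiction.
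\end{proof}

\subsection{Exclusion of branch points}

\begin{proposition}\label{Pro:immersion}
The map $f$ is a minimal immersion of $S$. Moreover:

(a) $\mathcal P\circ u$ maps no interior point of $\triangle$ to $T_+\cup T_-$.

(b) If $x$ lies on an open edge and $\mathcal P(u(x))\in T_\e$, then $f$ is transverse to $T_\e$ at $[1,x]$.
\end{proposition}

\begin{proof}
Let $x\in\triangle$ be a point such that $u(x)$ lies on a face of $B$ belonging to a barrier $T$. This holds for every $x\in\partial\triangle$. Take a conformal chart $\zeta$ of $S$ centered at $[1,x]$ as in section \ref{ssec:closed}, and apply Lemma \ref{Lem:max}. Since $u$ takes values in $B$, we can choose the sign of $d$ so that $h\geq0$ on the part of the chart which belongs to $\{1\}\times\triangle$. The function $h$ is not identically zero. Otherwise, by analyticity, all of $f(S)$ would lie in $T$, contrary to Lemma \ref{Lem:notin}.

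If $x$ is an interior point, then $\re(b\zeta^m)\geq0$ for all $\zeta$, which is impossible. This proves (a).

If $x\in\partial\triangle$, then $\re(b\zeta^m)\geq0$ on the sector $0\leq\arg\zeta\leq\pi/l$. Here $l=1$ on an open edge, and $\pi/l$ is the angle of $\Gamma$ at a vertex. Hence
$$\mu\leq m\leq l .$$
On an open edge this gives $\mu=m=1$. So $f$ is an immersion there, and $dh\neq0$, which proves (b).

At a vertex, the two sides of the sector are mapped to the two edges leaving the vertex. So these edges have the directions $\re X$ and $\re(Xe^{i\mu\pi/l})$. Since $\mu\pi/l\leq\pi$, the angle between these directions is exactly $\mu\pi/l$. It is also equal to $\pi/l$. Hence $\mu=1$.

In the interior of $\triangle$ there are no branch points by Theorem \ref{Thm:MY}. By equivariance, $f$ is an immersion on all of $S$.
\end{proof}

\section{The number and the symmetry of the minimal surfaces}\label{Sec:number}

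\subsection{Primitivity and area}

\begin{proposition}\label{Pro:primitive}
The immersion $f$ is primitive.
\end{proposition}

\begin{proof}
If $f$ factored through a covering of degree greater than one, then every point of $S$ would share its image and its tangent plane with another point. So it is enough to show that exactly one point of $S$ has image $-Q_-$ and tangent plane $\Pi$.

Let $[\gamma,x]$ be such a point. By Lemma \ref{Lem:group}(b), the point $[1,x]$ has image $\pm Q_-$ and tangent plane $\Pi$. By Lemma \ref{Lem:tori}(c), $f$ is tangent to $T_+$ there. So $x$ is a vertex, by Proposition \ref{Pro:immersion}. The only vertex over $\pm Q_-$ is $V$. It gives $4n/2n=2$ points of $S$, which are exchanged by $\tau$. Their images are $-Q_-$ and $Q_-$, and their tangent plane is spanned by $P_+$ and $P_-$, so it is $\Pi$. This proves the claim.
\end{proof}

\begin{proposition}\label{Pro:area}
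We have $cJ\leq\Area(f)\leq CJ$.
\end{proposition}

\begin{proof}
We have $\Area(f)=4n\Area(u)$, so the upper bound follows from Lemma \ref{Lem:polygon}(c). For almost every $t\in(0,J\pi)$, the set $\{\theta\circ u=t\}$ is a compact one dimensional manifold with exactly two boundary points, one on $\lambda_+$ and one on $\lambda_-$. It contains an arc joining them. This arc has length at least $a$ by Lemma \ref{Lem:group}(c). The coarea formula and Lemma \ref{Lem:cover}(a) give
$$aJ\pi\leq(1+1/\sin a)^{1/2}\Area(u).\qedhere$$
\end{proof}

\subsection{The main theorems}

We will use one more observation. The points of $S$ with trivial stabilizer in $G$ form the interiors of the copies of $\triangle$. The points whose stabilizer has order greater than two are the vertices. So the surface $S$ together with the group $G$, viewed as a group of maps of $S$, determines the polygon $\triangle$ with its conformal structure and its metric. On the other hand, if $\chi(S)<0$, then by Hurwitz's theorem a conformal structure on $S$ has at most $84|\chi(S)|$ automorphisms, including those which reverse orientation. Consequently:

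\begin{itemize}
\item[$(*)$] If $\chi(S)<0$, the number of polygons which can arise in this way from one conformal (or Riemannian) surface is bounded, up to conformal equivalence (or isometry), in terms of $\chi(S)$.
\end{itemize}

\begin{theorem}\label{Thm:main}
Let $S$ be a closed surface with $\chi(S)<0$, orientable or not. Then there is a sequence of primitive minimal immersions of $S$ into $S^3$ whose areas tend to infinity, and whose induced conformal structures are pairwise inequivalent.
\end{theorem}

\begin{proof}
Take $k=1$ and $\mathbf j=(J)$. If $S$ is orientable of genus $g\geq2$, use $\Gamma_O$ with $n=g+1$. If $S$ has $n\geq3$ cross-caps, use $\Gamma_N$ with this $n$. By Lemma \ref{Lem:type} and Propositions \ref{Pro:immersion}, \ref{Pro:primitive} and \ref{Pro:area}, we get primitive minimal immersions $f_J$ of $S$ with $\Area(f_J)\to\infty$.

Here $\triangle$ is a quadrilateral. We have $\theta\circ u\leq0$ on one edge, and $\theta\circ u\geq J\pi$ on the opposite edge. The Dirichlet integral of $\theta\circ u$ is at most $C\Area(u)\leq CJ$, for a suitable $C$. So the extremal distance between these two edges is at least $(J\pi)^2/(CJ)$, which tends to infinity. By $(*)$, each conformal structure occurs for only finitely many $J$, and we pass to a subsequence.
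\end{proof}

Together with Almgren's theorem \cite{A}, and Lawson's results \cite{L} on the projective plane and on the surfaces $\tau_{m,k}$, this gives the complete list.

\begin{corollary}
A closed surface has infinitely many non-congruent primitive minimal immersions into $S^3$ if and only if it is neither the sphere nor the projective plane.
\end{corollary}

Let $N_S(A)$ be the number, possibly infinite, of congruence classes of primitive minimal immersions of $S$ into $S^3$ with area at most $A$.

\begin{theorem}\label{Thm:count}
Let $n\geq2$ and $k\geq1$. Let $S$ be orientable of genus $nk-1$, or non-orientable with $n(2k-1)$ cross-caps, and suppose that $\chi(S)<0$. Then
$$N_S(A)\geq cA^k$$
for all large $A$. In particular $N_S(A)\geq cA^{(g+1)/2}$ when $S$ is orientable of odd genus $g\geq3$.
\end{theorem}

\begin{proof}
If $S$ is orientable and $n=2$, then $\chi(S)<0$ forces $k\geq2$. So every tuple $\mathbf j$ with all $j_i\geq2$ is allowed in section \ref{ssec:polygon}. It gives a primitive minimal immersion of $S$ of area at most $CJ$. For large $A$, the number of such tuples with $J\leq A/C$ is at least a constant times $A^k$.

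It remains to bound the number of tuples which give one congruence class. The edges of $\Gamma$ have the lengths $j_i\pi$, $j_i\pi+\pi/2$, $j_i\pi+\pi$, $\pi/2$ or $a$, in a pattern which depends only on $k$ and on the type of $\Gamma$. So the cyclic sequence of edge lengths determines $\mathbf j$, once we know which vertex is $V$ and which edge at $V$ belongs to $\lambda_+$. Hence one isometry class of polygons comes from at most $2(2k+2)$ tuples. Congruent immersions induce isometric metrics, so $(*)$ gives the required bound.
\end{proof}

\subsection{The maximal extendable action}

Let $\iota(z,w)=(\bar z,-\bar w)$. This is a $\pi$-rotation which does not belong to $G$, and $\iota\rho_{\e\delta}\iota=\rho_{-\e,-\delta}$. So $G$ and $\iota$ generate a subgroup $\widehat G$ of $SO(4)$ of order $8n$.

Let $n=g+1\geq3$. If we formally take $J=0$ in section \ref{ssec:polygon}, then $\Gamma_O$ becomes the quadrilateral with vertices $P_+,Q_+,P_-,-Q_-$, which generates $\xi_{g,1}$. The rotation $\iota$ preserves this quadrilateral and Lawson's disk, so $\widehat G$ acts on $\xi_{g,1}$. The elements which preserve the orientation of the surface form a subgroup of order $4(g+1)$. This is the group $Isom^+(\xi_{g,1})$ of \cite[Section 5]{BWW}. By \cite{WWZZ} it gives a maximal extendable action, unless $g$ is a square or lies in a finite list.

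\begin{proposition}\label{Pro:sym}
Let $g\geq2$, let $J>0$ be even, and let $S=S_O(g+1;(J))$. Then $\widehat G$ acts isometrically on $S$, the immersion $f$ is $\widehat G$-equivariant, and there is a $\widehat G$-equivariant homeomorphism from $S$ to $\xi_{g,1}$.
\end{proposition}

\begin{proof}
We have $F_\e\circ\iota=F_{-\e}$ and $\iota(c_{\e\delta}(s))=c_{-\e,-\delta}(-s)$. Since $J$ is even, $\iota$ lifts to an orientation preserving involution $\tilde\iota$ of $W$ with $\theta\circ\tilde\iota=J\pi-\theta$. It preserves $B$, and $\tilde\iota(\lambda_\e(s))=\lambda_{-\e}(J\pi-s)$. Thus $\tilde\iota$ acts on $\Gamma$ without fixed points, and so preserves the orientation of $\Gamma$. Therefore it preserves each of the two components of $\partial B\setminus\Gamma$. Let $E$ be one of them.

Let $D=u(\triangle)$. By Proposition \ref{Pro:immersion}(a), and the same argument for the two end faces, the interior of $D$ lies in the interior of $B$. Let $\Omega$ be the region between $D$ and $E$. Then $\tilde\iota(\Omega)$ is the region between $\tilde\iota(D)$ and $E$, and $\tilde\iota(D)$ also has least area. If $\tilde\iota(D)\neq D$, the two disks meet only along $\Gamma$ by Theorem \ref{Thm:MY}. Then one of the two regions lies inside the other and has smaller volume. This is impossible, since they are isometric. So $\tilde\iota(D)=D$.

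Hence $\tilde\iota$ induces a conformal involution $\iota'$ of $\triangle$ which exchanges opposite edges. The formula $\iota[\gamma,x]=[\iota\gamma\iota,\iota'(x)]$ extends the action of $G$ on $S$ to $\widehat G$. The map $f$ is equivariant, so the action is isometric. The edges of $\triangle$ carry the labels $\rho_{+-},\rho_{++},\rho_{-+},\rho_{--}$ in cyclic order, and $\iota'$ is conjugate to a rotation by $\pi$. These data determine the action up to homeomorphism, and they are the same for $J=0$.
\end{proof}

Finally, we point out two things which are not proved here. We have no upper bound for $N_S(A)$. And when $g+1$ is a prime, Theorem \ref{Thm:count} gives only linear growth; we do not know whether an exponent proportional to $g$ is attained for every genus.

\end{document}
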